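# A unique gapped ground state that is unstable under a weak uniform field

Claude

*Autonomous unpublished manuscript*

**Abstract.** In every dimension $d\ge2$ we construct a translation-invariant quantum spin Hamiltonian of finite range with exactly one infinite-volume ground state. This state is a product state, and the spectral gap above it is at least $1$. Yet, once an arbitrarily weak uniform field of the appropriate sign is added, no ground state is gapped. Having a unique gapped ground state is therefore not an open condition, and a continuous quantum phase transition can occur at a point where the bulk gap is open. The excitations of the model are non-crossing strings of zero tension whose shapes are described by $XX$ chains. Uniqueness is proven by combining a Harnack inequality for the height of a string with local surgeries on ground states.

## 1 Introduction

This paper concerns the question whether a spectral gap above a *unique* ground state survives weak extensive perturbations. Whether gapped interactions form an open set is a basic issue in the theory of quantum phases; see [N, Sect. 4].

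Stability is known under structural assumptions. It holds for perturbations of on-site and classical Hamiltonians [Y, FP]. Del Vecchio, Fröhlich, Pizzo and Ranallo [DFPR], whose work is our starting point, proved it for the Ising chain in a magnetic field, and thereby controlled the low-energy spectrum of the strongly anisotropic $XXZ$ chain. It also holds for free fermions [H], and for frustration-free models with local topological order and suitable local gaps [BHM, MZ, NSY].

A gap alone does not suffice. In the standard examples of instability, the perturbation favours a competing ground state and turns the original one into a false vacuum; see [YL]. It is natural to expect that this is the only obstruction, so that a translation-invariant model is stable if it is gapped and has no other infinite-volume ground state. We prove that this is false for $d\ge2$, even when the ground state is a product state. To our knowledge, no counterexample was known.

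In our model a finite string costs energy at least $1$ because it has ends, while its energy per unit length is zero. An arbitrarily weak field therefore makes long strings condense. Infinite strings would seem to provide further ground states at zero field. They do not, because they repel each other and are too rough to be localized. Most of the paper is devoted to proving this.

The physical ingredients are known. Directed quantum strings were related to spin chains in [O, E], and their steric repulsion was studied in [Z]. The closest mechanism is the quantum Kasteleyn transition of constrained dimer models [P]. Our Lemma 3.1 is an operator counterpart of the existence of a wetting transition for random surfaces [CV], with a different proof. Lemma 3.3 is a form of Anderson's orthogonality catastrophe.

### 1.1 Definition of the model

Let $d=2$ and $F=2\cdot10^5$. Each site of $\mathbb Z^2$ is either empty or carries a colour in $\{0,1\}$ and $2F$ bits $a_1,\dots,a_F,b_1,\dots,b_F$. These states form an orthonormal basis of the one-site Hilbert space.

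An occupied site $(x,y)$ is drawn as a *link* in column $x$, namely the closed segment from $(x,y)$ to $(x+1,\,y+\sum_f a_f)$. Endpoints of links are called *vertices*. Two links in the same column *collide* if they intersect. A configuration without collisions is *admissible*. Its connected components, called *strings*, are disjoint graphs of functions $y(x)$ with slopes in $[0,F]$. A link is a *head* unless a link of the opposite colour ends at its left endpoint.

There are two kinds of *moves* at a vertex $v$, for each $f$.

* If exactly one link ends at $v$ and one starts there, exchange their bits $a_f$, or their bits $b_f$, provided these differ.
* If $v$ is an endpoint of only one link, exchange the bits $a_f$ and $b_f$ of that link, provided these differ.

The other vertices stay fixed, so $v$ is displaced vertically by $0$ or $\pm1$. A move is *allowed* if the links involved collide with no link before or after it, and $v$ does not land on an endpoint of another link. This condition is symmetric. Let $T$ be the sum of $|\xi'\rangle\langle\xi|$ over the allowed moves $\xi\to\xi'$. We define
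$$H=\frac{4F}{\pi}N+(2F+1)N_{\rm head}+M N_{\rm coll}-T,\qquad H_t=H-tN. \tag{1.1}$$
Here $N$, $N_{\rm head}$ and $N_{\rm coll}$ count the links, the heads and the colliding links, and $M$ is a sufficiently large constant. The interaction is translation invariant and of finite range, and $-tN$ is an on-site field. For $d\ge3$ we take decoupled copies on parallel planes. Let $\omega$ be the product state in which all sites are empty.

A state $\sigma$ of the quasi-local algebra is a *ground state* of $H_t$ if
$$\sigma(A^*[H_t,A])\ge0\quad\text{for all local }A. \tag{1.2}$$
It is *gapped*, with gap at least $\gamma>0$, if the left side is at least $\gamma(\sigma(A^*A)-|\sigma(A)|^2)$. This means that $0$ is a simple isolated eigenvalue of its GNS Hamiltonian. Summing (1.2) over Kraus operators shows that no local channel lowers the energy of a ground state.

### 1.2 Statement of the main result and organization of the paper

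**Theorem.** *Let $d\ge2$.*

(a) *The state $\omega$ is the only ground state of $H$.*

(b) *It has gap at least $1$. The empty configuration is also the unique ground state, with gap at least $1$, in every finite volume with empty boundary conditions, and on every torus of sufficiently large odd side.*

(c) *For every $t\in(0,1]$, no ground state of $H_t$ is gapped. Moreover, for small $t>0$ the GNS Hamiltonian of every ground state has spectrum in $(0,Ct^{1/6}]$.*

(d) *As $t\downarrow0$, all ground states of $H_t$ converge to $\omega$. The ground-state energy per site, $e(t)$, vanishes for $t\le0$, and for small $t>0$*
$$-\frac{Ct}{\log(1/t)}\le e(t)\le-\frac{t^2}{C}.$$

**Remark 1.1.** Part (a) covers all ground states, translation invariant or not. Hence finite-volume ground states converge to $\omega$ for arbitrary boundary conditions. By (d), $e$ is once but not twice differentiable at $0$, so $t=0$ is a continuous phase transition.

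**Remark 1.2.** No uniform gap is claimed on even tori, where a string can close after one turn without a head. The construction says nothing about $d=1$. We have not tried to minimize the on-site dimension.

**Summary of contents.** In Sect. 2 we describe strings by free fermions and outline the proof. Sect. 3 contains the estimates for one string. In Sect. 4 we define surgeries and show that they are consistent with (1.2). In Sect. 5 we control the energy of infinite strings and prove the theorem.

**Notation.**

1) $C$ denotes absolute constants, which may change from line to line.

2) Probabilities $\mathbb P$ refer to measurement in the configuration basis.

3) A *window* is a finite interval of columns. To *erase* links is to reset their sites to the empty state.

4) From now on $d=2$. The general case follows because (1.2) and the gap inequality restrict to each plane.

## 2 Proof strategy

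### 2.1 Strings as free-fermion chains

Read along a string, each of the $2F$ bits forms a *lane*. If other strings are ignored, the moves at inner vertices make each lane an $XX$ chain. In Jordan–Wigner fermions, we set for an interval $I$
$$\kappa_j=-(c_j^*c_{j+1}+c_{j+1}^*c_j),\qquad H_I=\sum_{j,j+1\in I}\kappa_j+\frac2\pi|I|.$$
The constants account for the first term of (1.1). For a whole finite lane we write $H_{\rm lane}$.

Let $h=h_+-h_-$ be the operator on $\ell^2(\mathbb Z)$ with symbol $-2\cos k$. Define $\Gamma$ by $\langle c^*(f)c(g)\rangle=\langle g,\Gamma f\rangle$, and put $n(f)=c^*(f)c(f)$. The diagonal entries of $h_-$ equal $2/\pi$. Hence, as in the Berezin–Li–Yau inequality, for real finitely supported $\chi$,
$$\sum_j\chi_j\chi_{j+1}\langle\kappa_j\rangle+\frac2\pi\sum_j\chi_j^2=\|\Gamma^{1/2}\chi h_+^{1/2}\|_{\rm HS}^2+\|(1-\Gamma)^{1/2}\chi h_-^{1/2}\|_{\rm HS}^2. \tag{2.1}$$
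In particular $H_I\ge0$. In the Fermi sea $\Gamma=1_{h<0}$ we have $\langle H_I\rangle=2/\pi$.

**Lemma 2.1.** *On the span of the finite admissible configurations, in the sense of quadratic forms,*
$$H\ge\sum_{\rm strings}\Big(1+\sum_{\rm lanes}H_{\rm lane}\Big). \tag{2.2}$$
*On the span of all nonempty finite configurations, $H\ge1$.*

*Proof.* Moves preserve the ranges, the colours and the vertical order of the strings. A sector with these data fixed embeds in the tensor product of one-string spaces, and $H$ is the compression of the sum of the one-string Hamiltonians. The end moves of a string have total norm at most $2F$, and every finite string has a head. This proves (2.2).

Colliding links never move. In a sector with $n\ge1$ of them, deleting them leaves an admissible configuration. Apart from the term $Mn$, this changes the Hamiltonian by at most $Cn$ in norm, with $C$ independent of $M$. So $H\ge(M-C)n\ge1$ there. $\square$

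This proves part (b), except for the torus.

### 2.2 The excess energy

For a bi-infinite string, each lane is a *chain* indexed by $\mathbb Z$. For a semi-infinite string, the end move joins the lanes $a_f$ and $b_f$ into one chain indexed by $\mathbb Z$. In both cases, call the $F$ chains containing an $a$-lane *geometric*.

The vertex at $x$ corresponds to one bond in each geometric chain. Its height rises by one when a particle crosses such a bond from right to left. On any finite stretch, therefore,
$$y(x)=y_*+N_{<x}, \tag{2.3}$$
where $N_{<x}$ counts the particles to the left of these bonds and $y_*$ is unaffected by moves in the stretch.

A *state of a string* is a state on the algebra generated by bounded functions of the heights and by the local operators that conserve the particle number of each chain. A string may be present only with probability $p\le1$. We then use a positive functional of norm $p$ and read $1-\Gamma$ as $p-\Gamma$. The estimates below are unaffected.

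For $g\ge0$ put
$$\mathcal E[g]=\sum_{\rm chains}\Big(\operatorname{Tr}\,g(|h|)1_{h>0}\Gamma+\operatorname{Tr}\,g(|h|)1_{h<0}(1-\Gamma)\Big)\in[0,\infty],$$
with traces understood in symmetrized form. We write $E$, $E^{\ge\varepsilon}$ and $E^{(2)}$ for $g(\lambda)=\lambda$, $\lambda1_{\lambda\ge\varepsilon}$ and $\lambda^2$. The *excess energy* $E$ is the usual energy relative to the Fermi sea. Clearly
$$E^{(2)}\le2E,\qquad E^{(2)}\le2E^{\ge\varepsilon}+\varepsilon E. \tag{2.4}$$
If $E<\infty$, the compressions of $\Gamma$ to $\{h\ge\varepsilon\}$ and of $1-\Gamma$ to $\{h\le-\varepsilon\}$ are trace class.

**Lemma 2.2.** (i) *$E\le\liminf_{I\uparrow\mathbb Z}\sum_{\rm chains}\langle H_I\rangle$.*

(ii) *If $E<\infty$, then $\langle\kappa_j+2/\pi\rangle\to0$ as $|j|\to\infty$, and $E$ lies between the lower and upper limits of*
$$G_K=\sum_{\rm chains}\sum_{|j|\le K}\langle\kappa_j+2/\pi\rangle.$$
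*The same holds for sums over finitely many strings.*

*Proof.* Part (i) follows from (2.1) by lower semicontinuity.

For (ii), translates of a fixed vector tend weakly to zero. By the trace class property and density, the translates of $\Gamma$ tend weakly to the Fermi sea. This gives the first claim.

Let $\chi$ be the trapezoid centred at $1/2$ that equals $1$ up to distance $n$ and $0$ beyond distance $2n$. If $\hat g_l$ are the Fourier coefficients of $h_\pm^{1/2}$, then
$$\|[\chi,h_\pm^{1/2}]\|_{\rm HS}^2\le2\sum_l|\hat g_l|^2\min(l^2/n,|l|)\to0,$$
because $h_\pm^{1/2}\in W^{1,3/2}\subset H^{1/2}$. So the right side of (2.1), summed over chains, tends to $E$. Up to $O(1/n)$, the left side is a convex combination of the $G_K$ with $K\ge n-1$. $\square$

### 2.3 Outline of the uniqueness proof

A string with $E=0$ cannot pass through a given site with positive probability. It therefore suffices to show that strings in a ground state have no excess energy.

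For an isolated string, this energy can be extracted by a local *cooling* operation. The difficulty is that cooling displaces the string, and there may be infinitely many others in the way. Erasing these costs the energy of new ends, which may exceed the gain.

Instead we push them upwards over a long window, at almost no cost. The push must be absorbed somewhere. We find a distant string with small $E^{(2)}$, and the Harnack inequality shows that there is room above it along its entire length, with high probability.

## 3 Estimates for a single string

### 3.1 Near contacts

**Lemma 3.1.** *Let $W_x\subset\mathbb Z$ be sets determined by a configuration of degrees of freedom other than the string. If $y(x)\notin W_x$ almost surely for all $x$, then for $D\ge1$*
$$\sum_x\mathbb P\big(\operatorname{dist}(y(x),W_x)\le D\big)\le C^DE^{(2)}.$$

*Proof.* Fix $x$. We derive an operator inequality between norm limits of local observables. By (2.3), we may do so in the Fock space of the geometric chains, with $y_*$ a number. Let $P$ project $\ell^2(\mathbb Z)$ onto the sites $j\le0$, taken to be those left of $x$. The subscript $f$ labels the chain.

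*Step 1: modes.* Put $r=10^{-3}$. For $m\ge1$, let $u_m$ and $v_m$ have as Fourier transforms the normalized indicators of $\frac\pi2+[r^m,2r^m]$ and $\frac\pi2-[r^m,2r^m]$. Then
$$\langle v_l,Pu_m\rangle=\frac{r^{-(l+m)/2}}{2\pi}\int_{r^l}^{2r^l}\!\!\int_{r^m}^{2r^m}\frac{dk\,dk'}{1-e^{-i(k+k')}}.$$
This has modulus at least $1/30$ for $l=m$, and at most $r^{|l-m|/2}/5$ otherwise. By Schur's test, every leading block of this matrix has an inverse of norm at most $60$.

Let $e_1,e_2,\dots$ be obtained from $Pu_1,Pu_2,\dots$ by Gram–Schmidt. It follows that there are $\tilde u_m\in\operatorname{span}(u_1,\dots,u_m)$ and $\tilde v_m\in\operatorname{span}(v_1,\dots,v_m)$, of norm at most $60$, with
$$P\tilde u_m=e_m,\qquad\langle\tilde v_m,e_l\rangle=\delta_{lm}\quad(l\le m).$$

*Step 2: weights.* The projections $X_m=1-\prod_f(1-n_f(e_m))$ commute with each other and with $y(x)$. Set $g_1=1$, and let $g_{m+1}$ be $2g_m$ if $X_m=1$ and $g_m/2$ otherwise. Let $\tau$ be the first $n$ with $\sum_{m\le n}g_m\ge5$, and put $w_m=g_m1_{\tau\ge m}$. Then $w_m$ depends only on $X_1,\dots,X_{m-1}$.

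Summing $g_{m+1}-g_m=g_m(3X_m-1)/2$ gives $3\sum_{m\le n}g_mX_m\ge\sum_{m\le n}g_m-2$. Hence
$$1\le\sum_{m\le n}\sum_fw_m\,n_f(e_m)+1_{\tau>n},\qquad\sum_{m>l}w_m\le15\cdot1_{\tau>l}. \tag{3.1}$$

*Step 3: late stopping is unlikely.* Let $\nu_m=\sum_f(n_f(u_m)+1-n_f(v_m))$. Let $\Pi_l$ project onto the joint kernel of $\nu_1,\dots,\nu_l$, with $\Pi_0=1$.

Take $\psi\in\operatorname{Ran}\Pi_l$ and $m\le l$. Let $G$ be a product of projections $1-n_{f'}(e_{m'})$ with $m'\le m$ and $(m',f')\ne(m,f)$. The operator $c_f^*(\tilde v_m)$ commutes with $G$ and annihilates $\psi$. Thus $G\psi=c_f^*(\tilde v_m)c_f(e_m)G\psi$, and
$$\|(1-n_f(e_m))G\psi\|^2\le q\|G\psi\|^2,\qquad q=1-60^{-2}.$$
If $\tau>l$, then $g_l<5$, so at least $(l-3)/2$ of $X_1,\dots,X_{l-1}$ vanish. Iteration and a union bound give
$$\|1_{\tau>l}\psi\|^2\le C\theta^l\|\psi\|^2,\qquad\theta=2q^{F/2}. \tag{3.2}$$
Our choice of $F$ ensures $2\theta<r^3$.

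*Step 4: comparison of adjacent heights.* For fixed $n$ define a seminorm by
$$|||\psi|||^2=\sum_{m\le n}\sum_f\|w_m^{1/2}c_f(\tilde u_m)\psi\|^2+\|1_{\tau>n}\psi\|^2.$$
Note that $c_f(\tilde u_m)$ commutes with $w_m$ and annihilates $\operatorname{Ran}\Pi_l$ for $m\le l$. By (3.1) and (3.2), $|||\psi|||^2\le C\theta^l\|\psi\|^2$ on $\operatorname{Ran}\Pi_l$, for $l\le n$. Write a general unit vector as $\sum_{l<n}(\Pi_l-\Pi_{l+1})\psi+\Pi_n\psi$. Since $\Pi_l-\Pi_{l+1}\le\nu_{l+1}$, Cauchy–Schwarz gives
$$|||\psi|||^2\le C\sum_{l=1}^n(2\theta)^l\langle\psi,\nu_l\psi\rangle+C(2\theta)^n.$$

For $W\subset\mathbb Z$, let $1_W$ be the indicator of $y(x)\in W$. The operator $c_f(e_m)$ lowers $y(x)$ by one, so $c_f(e_m)1_{W+1}=1_Wc_f(e_m)$. Also
$$c_f(e_m)=c_f(\tilde u_m)-c_f((1-P)\tilde u_m),$$
and the last operator commutes with $y(x)$ and $w_m$. Therefore (3.1) yields
$$\|1_{W+1}\psi\|^2\le\sum_{m\le n}\sum_f\|w_m^{1/2}1_Wc_f(e_m)\psi\|^2+\|1_{\tau>n}\psi\|^2\le C\|1_W\psi\|^2+2|||\psi|||^2.$$
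The remainder is independent of $W$, so $W$ may depend on the other degrees of freedom. Evaluating in our state and letting $n\to\infty$, we obtain the Harnack inequality
$$\mathbb P(y(x)\in W+1)\le C\,\mathbb P(y(x)\in W)+C\sum_l(2\theta)^l\langle\nu_l(x)\rangle. \tag{3.3}$$
Reflecting the chains gives the analogous inequality for $W-1$.

The sum of $|u_l\rangle\langle u_l|$ over all translates has symbol $2\pi|\hat u_l|^2\le2\pi r^{-3l}h_+^2$, and likewise for $v_l$ with $h_-$. As $2\theta<r^3$, the remainders in (3.3) sum over $x$ to at most $CE^{(2)}$. Iterating (3.3) from $W=W_x$ proves the lemma. $\square$

Let $\mathcal N_D$ count the vertices that have another vertex within distance $D$ on the same vertical line.

**Corollary 3.2.** *In any state of finitely many disjoint finite strings,*
$$\langle\mathcal N_D\rangle\le C^D\sum_{\rm strings}\Big\langle1+\sum_{\rm lanes}H_{\rm lane}\Big\rangle.$$

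*Proof.* Extend each lane of one string to $\mathbb Z$ by tensoring with the restrictions of the Fermi sea to the two half-lines. By Lemma 2.2(i), the extended string has $E\le C+\sum\langle H_{\rm lane}\rangle$. Apply Lemma 3.1, taking for $W_x$ the heights of the other strings when $x$ is in the original range, and the empty set otherwise. Then sum over the strings. $\square$

### 3.2 Roughness

**Lemma 3.3.** *Along any sequence of states with $E\to0$, we have $\sup_y\mathbb P(y(x)=y)\to0$.*

*Proof.* We may assume that the states are normalized. Then $\Gamma$ tends weakly to a projection, so the state of each chain tends to the Fermi sea.

Fix $\alpha\in(0,2\pi)$ and $n$. Let $U=e^{i\alpha y(x)}$ and $Z=\frac1n\sum_{m\le n}n_1(u_m)$. Then $Z'=U^*ZU$ is the mean occupation of the modes $e^{-i\alpha P}u_m$. By Step 1 above, its expectation $z$ in the Fermi sea is at least $|e^{i\alpha}-1|^2/900$. Its variance there is at most $1/n$. Now
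$$z\langle U\rangle=\langle ZU\rangle-\langle U(Z'-z)\rangle,$$
and $\langle Z\rangle\to0$. So $\limsup|\langle U\rangle|\le1/(z\sqrt n)$ for every $n$, and $\langle U\rangle\to0$. Fourier inversion in $\alpha$ and dominated convergence finish the proof. $\square$

### 3.3 Lifting and cooling

An *operation* is a quantum instrument on finitely many bits of a string, with outcomes success and failure. On success it must conserve the particle number of each chain, so it moves finitely many vertices by a bounded amount. Its *cost* is the change of $\sum_{\rm chains}\langle H_I\rangle$ for large $I$, summed over both outcomes.

**Lemma 3.4 (lifting).** *Consider a bi-infinite string with $E<\infty$, a window $I$, an integer $s\ge0$ and $\delta>0$. There is an operation outside $I$, with cost and failure probability at most $\delta$, which on success raises the vertices in $I$ by $s$ and all others by between $0$ and $s$. These bounds are unaffected by previous operations or height measurements inside $I$.*

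*Proof.* For a finitely supported unit vector $f$, consider the Kraus operators $c^*(f)$ for success and $n(f)$ for failure. They replace $1-\Gamma$ by its compression to $f^\perp$. So the cost is at most $3\|hf\|$ in any state, and the failure probability is $\langle f,\Gamma f\rangle$.

Take $f$ in the spectral subspace $\{\varepsilon\le h\le2\varepsilon\}$, translate it far away, and approximate it by a finitely supported vector. By the trace class property, both quantities become as small as we wish. A particle can be removed in the same way.

Insert $s$ particles far to the left of $I$ in one geometric chain and remove $s$ far to the right, using modes with disjoint supports. The displacements follow from (2.3). The occupation of each mode commutes with all the other Kraus operators, so a union bound controls failure. $\square$

**Lemma 3.5 (cooling).** *Let $\varepsilon,\delta,\beta,E_0>0$. For each state with $E\le E_0$ there is an operation with failure probability at most $\delta$ and cost at most $-E^{\ge\varepsilon}+\delta$. Its success part $\Psi$ satisfies*
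$$\Psi^*(e^{\pm\beta y(x)})\le C'e^{\pm\beta y(x)}\quad\text{for all }x, \tag{3.4}$$
*where $C'$ depends only on $\varepsilon,\delta,\beta,E_0$.*

*Proof.* We use the standard damping of energy-filtered modes. Choose $u$ with $\hat u$ smooth, supported in $\{h\ge\varepsilon/2\}$, and large on $\{h\ge\varepsilon\}$. In each chain, run for unit time the Lindblad evolution with jump operators $c(u^j)$, $|j|\le n$, where $u^j$ is the translate by $j$. Record the jumps.

This replaces $\Gamma$ by $e^{-A/2}\Gamma e^{-A/2}$, where $A=\sum_{|j|\le n}|u^j\rangle\langle u^j|$. As $n\to\infty$, $A$ tends strongly to $2\pi|\hat u|^2$. By the trace class property, the energy change tends to
$$-\operatorname{Tr}\,h\,(1-e^{-2\pi|\hat u|^2})\,\Gamma.$$
Treat the holes in $\{h\le-\varepsilon/2\}$ in the same way. For suitable $u$ and large $n$, the cost is at most $-E^{\ge\varepsilon}+\delta/2$. The mean number of jumps is at most $2E_0/\varepsilon$. With $n$ fixed, truncating the modes to finite support changes these quantities arbitrarily little.

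Declare failure if there are more than $n_0$ jumps. By Markov's inequality, this has probability at most $\delta/2$ for some $n_0=n_0(\varepsilon,\delta,E_0)$. Otherwise restore the particle numbers by at most $n_0$ distant insertions or removals, as in Lemma 3.4.

For (3.4), put $Y=e^{\pm\beta N_{<x}}$. Give a jump $c=c(u^j)$ in a geometric chain the weight $z_j=e^{\pm\beta}$ if $j$ is left of $x$, and $z_j=1$ otherwise. The operator
$$Y^{-1/2}\big(z_jc^*Yc-\tfrac12\{c^*c,Y\}\big)Y^{-1/2}$$
vanishes if $u^j$ lies entirely on the same side of $x$ as $j$. In general, its norm is at most a constant times the norm of the part of $u^j$ on the other side. These norms are summable in $j$, uniformly in $x$, $n$ and the truncation. Holes are treated with the inverse weights.

The weighted semigroup is positive, so it multiplies $Y$ by at most a constant. On success the total weight is at least $e^{-\beta n_0}$, and restoring the particle numbers contributes at most $e^{\beta n_0}$. This proves (3.4). $\square$

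## 4 Surgery on ground states: definition and consistency

### 4.1 First properties of ground states

Let $\sigma$ be a ground state of $H_t$, with $0\le t\le1$. Let $\rho_\Lambda$ be its restriction to a square $\Lambda$, extended by empty sites. Replacing the state in $\Lambda$ is a local channel. Hence, for every state $\rho'$ of $\Lambda$,
$$\operatorname{Tr}\rho_\Lambda H_t\le\operatorname{Tr}\rho'H_t+C|\partial\Lambda|. \tag{4.1}$$

**Lemma 4.1.** (i) *Configurations are almost surely admissible.*

(ii) *If $C^Dt\le1/2$, then $\limsup_{|\Lambda|\to\infty}\sigma(N_\Lambda)/|\Lambda|\le2/D$.*

(iii) *If $t=0$, there are almost surely no finite strings. In each column, the expected number of links with $|y|\le Y$ is $o(Y)$.*

*Proof.* (i) The projection onto a collision at a given site commutes with every term of $H_t$. Measure it, and erase that link if it collides. This creates no collision, so it lowers the energy by at least $M-C$ times the probability of the event.

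(ii) In $\Lambda$ we have $N\le\mathcal N_D+|\Lambda|/D+|\partial\Lambda|$. Corollary 3.2, (2.2) and (4.1) with $\rho'$ empty give $\langle\mathcal N_D\rangle\le C^D(t\langle N\rangle+C|\partial\Lambda|)$.

(iii) Fix a finite range of columns. Let $p(y)$ be the probability of a string with exactly this range and left end at height $y$. Erase all such strings with $|y|\le Y$. By (2.2) this gains at least $1$ per string, up to the moves across the two limiting heights. So
$$\sum_{|y|\le Y}p(y)\le C\sum_{|y|\in\{Y,Y+1\}}p(y).$$
The right side is bounded, so $p$ is summable. The right side then tends to zero, so $p=0$.

Consequently, each link of the given column with $|y|\le Y$ belongs to its own string, which has at least $Y$ links in a fixed square of side $CY$. Now apply (ii) with $D\to\infty$. $\square$

### 4.2 Marked strings and layers

Let $t=0$. Fix an integer $y_0$ and one of three *types* of vertices: left ends, right ends, or all vertices. The third type will be used only after ends have been excluded. The *marked strings* are those with a vertex of this type on $\{0\}\times[y_0,\infty)$. We number them $1,2,\dots$ upwards. Put
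$$\eta=\mathbb P\big((0,y_0-1)\text{ or }(0,y_0)\text{ is a vertex}\big).$$
By Lemma 4.1(iii), $\eta\to0$ along a sequence $y_0\to-\infty$.

By the same lemma, for each $R$ there is $Y_R\ge2R$ such that the *corridors* $\{|x|\le2R,\ ||y|-Y_R|\le R\}$ are empty with probability at least $1-R^{-6}$. Condition $\sigma$ on this event, restrict it to the box $[-R,R]\times[-Y_R,Y_R]$, and extend it by empty sites. Call the result $\rho_R$.

Take copies of the spin system, called *layers*, indexed by $0,1,2,\dots$. Let $\tilde H$ be the sum of their Hamiltonians. A layered configuration is *compatible* if all its strings are disjoint. Let $J$ be the isometry that puts marked string $i$ into layer $i$ and everything else into layer $0$. With a fixed free ultrafilter, define
$$\langle\,\cdot\,\rangle=\lim_R\operatorname{Tr}(J\rho_RJ^*\,\cdot\,).$$
Events concerning finitely many marked strings and their surroundings in a window have the same probabilities as in $\sigma$. Layer $i$ carries a state of an infinite string, possibly of norm less than one. Let $E_i$ be its excess energy.

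A *surgery* is a channel on the layers in a window with the following properties:

* it changes finitely many marked layers and is diagonal in the others;
* it erases links or displaces them by bounded amounts;
* it produces compatible configurations from those in the support of $J\rho_RJ^*$, for large $R$.

Let $\Delta$ denote the limit over $R$ of the change it causes in the expectation of $\tilde H$.

**Proposition 4.2.** *Every surgery satisfies $\Delta\ge-C\eta$.*

*Proof.* For large $R$, apply the following local channel to $\sigma$. Measure whether the corridors are empty, and stop if they are not. This changes $O(R^2)$ terms of $H$ by $O(R^{-3})$ each. If they are empty, apply $J$ to the box and perform the surgery. Then measure, in each column, the sequence of layer indices of the links from bottom to top, and superimpose the layers.

After the first measurement, the terms of $H$ at the horizontal sides of the box vanish throughout. A term at a vertical side acts away from the window and preserves the connections and the order of the links. It commutes with the subsequent steps, so its expectation does not change, whether the exterior is that of $\sigma$ or is empty. We may therefore compute the energy change starting from $\rho_R$.

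The operators $J^*\tilde HJ$ and $H$ differ only in the moves that carry a vertex between $(0,y_0-1)$ and $(0,y_0)$. These contribute at most $C\eta+o(1)$. The last step does not change the energy: the moves of $\tilde H$ between compatible configurations are exactly the allowed moves, and they preserve the measured sequences. The total change is nonnegative by (1.2). $\square$

Erasing a marked string in a window $I$ removes $\sum_{\rm lanes}H_I\ge0$. It also alters the moves at two vertices and creates at most one head. Doing so on an outcome of probability $p$ therefore raises the energy by at most $Cp$. This remains true after a failed operation inside $I$, because the affected bits are discarded and the operator giving the failure probability commutes with the boundary moves.

Our surgeries consist of operations and height measurements, after which an outcome-dependent set of *flagged* strings is erased in a large window. Every string on which an operation fails is flagged. Thus
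$$\Delta\le\text{costs of operations}+\text{energy changes from measurements}+C\,\mathbb E[\#\text{flagged}]. \tag{4.2}$$

## 5 Control of the excess energy and proof of the main theorem

### 5.1 Energy estimates

**Theorem 5.1.** *For each of the three types, $\sum_iE_i\le C\eta$.*

*Proof.* Erasing string $i$ in a window $I$ is a surgery with $\Delta\le C-\sum\langle H_I\rangle$. By Proposition 4.2 and Lemma 2.2(i), $E_i\le C$. Lemma 3.1 gives
$$\sum_x\mathbb P(\text{another vertex on the line }x\text{ is within }D\text{ of }y_i(x))\le C^DE_i^{(2)}. \tag{5.1}$$

**Semi-infinite strings.** We treat left ends; right ends are handled in the same way. Index the chains so that $\kappa_0$ is the end move. Fix $n$, and erase the strings $1,\dots,n$ in the columns $0,\dots,K-1$.

This does not increase the number of heads. In each chain it removes the bonds $|j|\le K$ and creates a new end move $\kappa'$. So the energy changes by at most
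$$-G_K+\sum_{\rm chains}\langle\kappa'+2/\pi\rangle, \tag{5.2}$$
where both terms are summed over the $n$ strings.

Let $K\to\infty$ along a subsequence on which $G_K$ tends to its upper limit and the bit states of the shortened strings, translated back, converge. By Lemma 2.2(ii), that upper limit is at least $\sum_{i\le n}E_i$. In the limit states, $\langle\kappa_j+2/\pi\rangle=0$ for $j\ne0$. Lemma 2.2 then shows that their total excess energy equals the limit of the second term in (5.2).

Choose cooling operations for these limit states, with $\varepsilon$ and $\delta$ small, and apply them to the shortened strings. Their costs cancel the second term in (5.2), up to an arbitrarily small error. Their range and maximal displacement do not depend on $K$.

If an operation fails, flag all $n$ strings. Otherwise measure whether one of them now meets another string, and flag all $n$ if so. The probability of a meeting is bounded by a tail of the convergent series (5.1), so it tends to zero. The measurement affects a bounded number of moves, so its energy change tends to zero as well. By (4.2) and Proposition 4.2, $\sum_{i\le n}E_i\le C\eta$.

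**Bi-infinite strings.** Now there are no ends, so all strings are vertically ordered. We set $y_i=+\infty$ if string $i$ is absent.

We will lift successive strings by nondecreasing amounts. We always *nest* the lifts: the window in which string $j+1$ is fully raised contains everything affected by the lift of string $j$, and all these windows contain the supports of the cooling operations. Outside the cooling supports, the lifts then preserve the order. If a lift fails, we flag all the lifted strings. By Lemma 3.4, the total contribution of the lifts to (4.2) is as small as we wish.

*Step 1: $\liminf_kE_k^{(2)}=0$.* Fix $\varepsilon,\delta>0$. By (5.1), there is an absolute $\beta$ such that
$$\sum_x\langle e^{-\beta(y_{i+1}(x)-y_i(x))}\rangle\le C,$$
where the expectation is restricted to both strings being present.

Cool the strings $i=2,4,\dots,2n$. After a success, measure whether
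$$y_{i-1}(x)-s<y_i(x)<y_{i+1}(x)+s \tag{5.3}$$
holds throughout the cooling support, and flag string $i$ if it does not.

By (3.4) and Markov's inequality, the expected number of $x$ at which (5.3) fails with $s-1$ in place of $s$ is at most $CC'e^{-\beta s}$. Only moves at such $x$ are affected by the measurement. We can therefore fix $s=s(\varepsilon,\delta)$, independently of $i$ and $n$, so that string $i$ contributes at most $-E_i^{\ge\varepsilon}+C\delta$ to (4.2).

Lift string $j$ by $(j-1)s$, for $j\le2n+1$. By (5.3), the unflagged strings among these remain ordered and lie above the unmarked ones.

To make room at the top, flag the next $m=\lceil\delta n\rceil$ strings and record their heights while erasing them. Let $B$ be the event that all $m$ are present and that, somewhere in the window, they lie within vertical distance $2ns$. If $B$ does not occur, the resulting configuration is compatible. If it does, also flag the strings $1,\dots,2n+1$.

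On $B$, the slope bound keeps these $m$ strings within distance $(2s/\delta+F)m$ on $m$ consecutive vertical lines. On each such line, at least $(m-1)/2$ of their spacings are at most $D=4(2s/\delta+F)$. By (5.1),
$$\tfrac12m(m-1)\,\mathbb P(B)\le C^{D}m.$$
So $n\,\mathbb P(B)$ stays bounded as $n\to\infty$. Proposition 4.2 now gives
$$\limsup_{n\to\infty}\frac1n\sum_{i\le n}E_{2i}^{\ge\varepsilon}\le C\delta.$$
Hence $\liminf_kE_k^{\ge\varepsilon}=0$ for every $\varepsilon$, and (2.4) proves the claim.

*Step 2: absorbing the displacement.* Fix $n,\varepsilon,\delta$, and cool the strings $1,\dots,n$. Let $s$ bound their displacements on success, and put $D=2ns$. Take $k>n$. Lift string $j$ by $(2j-1)s$ for $j\le n$, and by $D$ for $n<j\le k$. At every $x$, the total displacements of the unflagged strings are nondecreasing in $j$ and lie in $[0,D]$.

If the lifts succeed, measure whether $y_k(x)\ge y_{k+1}(x)$ at some $x$ affected by the lift of string $k$. If so, flag the strings $k+1,\dots,k+D$. This restores compatibility, because originally $y_{k+D+1}>y_k+D$.

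The probability of this outcome and the energy change from its measurement are bounded by $C\sum_x\mathbb P(y_{k+1}(x)-y_k(x)\le D+1)$, computed in the original state. By (5.1), (4.2) and Proposition 4.2,
$$\sum_{i\le n}E_i^{\ge\varepsilon}\le C\eta+Cn\delta+C^{D}E_k^{(2)}.$$
Since $D$ does not depend on $k$, Step 1 removes the last term. Let $\delta\to0$, then $\varepsilon\to0$, then $n\to\infty$. $\square$

### 5.2 Uniqueness of the ground state

We prove part (a). Start with left ends, and let $y_0\to-\infty$ with $\eta\to0$.

By Theorem 5.1 and (5.1), two given points of the line $x=0$ at distance $D$ are both of this type with probability at most $C^D\eta$. This probability is independent of $y_0$, so it vanishes. Thus there is almost surely at most one such vertex on the line.

For $y\ge y_0$, the probability that $(0,y)$ is of this type therefore equals $\mathbb P(y_1(0)=y)$. Since $E_1\le C\eta\to0$, it is zero by Lemma 3.3.

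Translates of ground states are ground states, so there are no left ends anywhere. The same argument excludes right ends, and then all vertices. Hence $\sigma=\omega$. $\square$

### 5.3 The gap on odd tori

Let the side $L$ be odd and large. Collisions are treated as in Lemma 2.1. Labelling the strings and their links passes to a finite cover of the graph of moves. Neither this nor dropping the constraints between different strings raises the bottom of the spectrum. It thus suffices to consider one self-avoiding string.

If the string has a head, its energy is at least $1$, as before. Otherwise it is a simple closed curve with alternating colours. Its winding numbers $(p,q)$ are coprime and its length $pL$ is even, so $p$ is even and $q$ is odd.

Its $a$-lanes hold $qL$ particles, which differs from half filling, $FpL/2$, by at least $L$. Applying (2.1) with $h-\lambda$ in place of $h$ gives
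$$H_I\ge\lambda(N_I-|I|/2)-C\lambda^2|I|,$$
where $N_I$ is the particle number of the lane. Drop the moves at one vertex and optimize over $\lambda$. The energy is then at least $L/(Cp)-2F$. This is at least $1$ if $L/p\ge D_0$, for a suitable absolute $D_0$.

If $L/p<D_0$, drop instead all moves on the line $x=0$. This leaves $p$ disjoint open strings on a cylinder. Corollary 3.2 applies to them, with periodic sets $W_x$. On each remaining line, at least $p/2$ spacings are at most $2D_0$. The energy is therefore at least
$$p\big(C^{-2D_0}(L-1)/2-1-2F\big)\ge1.$$
This completes part (b). $\square$

### 5.4 The perturbed Hamiltonian

*Proof of (d).* Limits of ground states as $t\to0$ satisfy (1.2) for $H$, so they equal $\omega$. Since $H\ge0$, we have $e(t)=0$ for $t\le0$. The lower bound follows from (4.1) and Lemma 4.1(ii), with $D$ of order $\log(1/t)$.

A string of length $\ell$, with alternating colours and each lane in a restriction of the Fermi sea, has energy at most $C_0-t\ell$ for an absolute $C_0$. It fits in a rectangle of area $C\ell^2$. Packing such rectangles with $\ell=\lceil2C_0/t\rceil$ gives the upper bound. It also shows that $\omega$ is not a ground state for any $t>0$. $\square$

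*Proof of (c).* Let $0<t\le1$, and suppose that a ground state $\sigma$ has gap $\gamma>0$. It contains strings with positive probability. Fix $\delta>0$. After a translation, we choose a class of strings that pass through the origin with positive probability, and two anticommuting self-adjoint unitaries $O,O'$ on such a string.

* If finite strings occur, take the strings with a fixed range of columns $[0,\ell)$. Let $O$ flip all colours, and let $O'$ be the sign given by the first colour.
* Otherwise take the strings covering $[0,\ell)$, with $\ell$ large. In the lane $b_1$, choose orthonormal $f_1,f_2,f_3$ supported in $[2,\ell-3]$ with $\|hf_j\|\le\delta$. Put $\zeta_j=c(f_j)+c^*(f_j)$, $O=i\zeta_1\zeta_2$ and $O'=i\zeta_2\zeta_3$.

Membership in the class is local and is preserved by moves. The operators $O,O'$ commute with the heights and with all moves that change them. Their commutators with the one-string Hamiltonian have norm at most $2\delta$.

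We now select one string of the class by a slowly varying cutoff. Let $y_i$ be the heights of these strings at $x=0$, and put $w(y)=(1-|y|/R)_+$. Let $g$ equal $0$ below $-R-R^2$ and $1$ above $-R$, and be linear in between. Put $L_i=\sum_{j:\,y_j\le y_i}g(y_j)$. Take a real Lipschitz $\varphi$ supported in $[-1/4,1/4]$ with $\int\varphi^2=1$. For $X\in\{1,O,O'\}$ define the local operator
$$A_s(X)=\sum_iw(y_i)\,\varphi(L_i-s)\,X_i.$$
On the support of $w$, the $L_i$ differ by nonzero integers, so at most one term is nonzero. Hence $A_s(O)$ and $A_s(O')$ anticommute, and both have square $A_s(1)^2$. With $Z_s=\sigma(A_s(1)^2)$, this implies
$$\sigma(A_s(O))^2+\sigma(A_s(O'))^2\le Z_s.$$
The two variances thus add up to at least $Z_s$. The gap inequality and stationarity give
$$\gamma\int Z_s\,ds\le\frac12\sum_{X=O,O'}\int\sigma\big([A_s(X),[H_t,A_s(X)]]\big)\,ds. \tag{5.4}$$

A move that changes some $y_i$ contributes the square of the change of the cutoff. After integration over $s$, each of the $O(R)$ positions in the support of $w$ contributes $O(R^{-2})$. Each of the $R^2$ positions on the slope of $g$ shifts $O(R)$ relevant labels by $R^{-2}$, and contributes $O(R^{-3})$. The remaining moves contribute at most $C\delta\int Z_s\,ds$.

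The right side of (5.4) is therefore at most $C/R+C\delta\int Z_s\,ds$. But $\int Z_s\,ds$ is at least the probability that a string of the class passes through the origin. Letting $R\to\infty$ gives $\gamma\le C\delta$, a contradiction for small $\delta$.

It remains to find small positive energies, which we do by a Feynman-type sum rule. Let $t$ be small, let $\Lambda$ have side $R$, and put $\nu=\sigma(N_\Lambda)$. By (4.1) and the trial state above, $\nu\ge tR^2/C$ for large $R$. By (2.2) and (4.1), the expected number of strings in $\rho_\Lambda$ and their total lane energy are at most $t\nu+O(R)$.

Let $A=\sum_{(x,y)\in\Lambda}\cos(kx+\alpha)\,b_1(x,y)$, with $b_1=0$ on empty sites, and let $A'=i[H_t,A]$. The first and third energy moments of the vector created by $A$ in the GNS space are
$$m_1=\tfrac12\sigma([A,[H_t,A]]),\qquad m_3=\tfrac12\sigma([A',[H_t,A']]).$$
Both are sums of local terms. Those near $\partial\Lambda$ or near an end contribute $O(R+t\nu)$. Elsewhere only the hopping in the lane $b_1$ matters.

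After averaging over $\alpha$, a bond of that lane contributes $-\sin^2(k/2)\langle\kappa_j\rangle$ to $m_1$. The local coefficients of $A'$ are $O(k)$. Those of $[H_t,A']$ are $O(k^2)$, because the $XX$ chain conserves its total current. So the averaged moments satisfy
$$m_1\ge(k^2/C-Ct)\nu-O(R),\qquad m_3\le C(k^3+t)\nu+O(R).$$
For $k=t^{1/3}$ and large $R$, we get $m_1>0$ and $m_3\le Ct^{1/3}m_1$. The spectrum therefore meets $(0,Ct^{1/6}]$. $\square$
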